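# Optimality of Stein's isotonized covariance estimator for general population covariance matrices, including when the dimension is much larger than the sample size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $n$ independent observations from $\mathcal N(0,\Sigma)$ in $\mathbb R^p$, and put $m=\min(p,n)$ and $N=\max(p,n)$. In 1975 Stein proposed to estimate $\Sigma$ by keeping the sample eigenvectors and correcting the eigenvalues through local averages, on windows chosen by an isotonizing algorithm. We prove that the expected Stein loss of this estimator exceeds that of the best choice of eigenvalues, made with full knowledge of $\Sigma$ and of the data, by at most $C(m/N)\log^3N$. This holds for every positive definite $\Sigma$ whenever $N\ge(1+\tau)m$, and $C$ depends only on $\tau$. For $p>n$ the comparison concerns the $n$ directions spanned by the data. No rule has a worst-case excess below $m/(2N)$, so the rate is optimal up to the logarithm. For $p<n$ it follows that Stein's estimator is minimax, up to the same additive error, over all orthogonally invariant parameter sets at once. The proof rests on a one-sided bound for local linear spectral statistics that requires no regularity of the population spectrum.

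## 1 Introduction

Inference on a covariance matrix $\Sigma$ has two basic tasks: testing a proposed value and estimating an unknown one. In high dimensions the sample eigenvalues are far from the population eigenvalues, and both tasks rely on corrections computed from the sample spectrum. Ding and Wang [5] studied testing in the regime
$$p\asymp n^\alpha,\qquad \alpha>1. \tag{1.1}$$
They proved central limit theorems for linear spectral statistics (LSS) and built tests from *local* LSS, which involve only the eigenvalues in a small window. Their $\Sigma$ is well conditioned, and the window is chosen by the user. A basic question remains. How much do local averages of eigenvalues reveal about a general $\Sigma$, and on which windows should they be taken?

We answer this question for estimation under Stein's loss
$$L(\widehat\Sigma,\Sigma)=\operatorname{Tr}(\widehat\Sigma\Sigma^{-1})-\log\det(\widehat\Sigma\Sigma^{-1})-p. \tag{1.2}$$
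Without prior information on the eigenvectors, it is natural to keep those of the sample and choose new eigenvalues. The benchmark is an *oracle* that makes this choice after seeing both $\Sigma$ and the data. The expected excess loss over the oracle is the *regret*.

The oldest use of local spectral averages for this purpose is due to Stein [24, 25]. He derived corrected eigenvalues from an unbiased estimate of the risk. These can be negative or out of order, so he pooled neighbouring values until they were positive and ordered. The resulting estimator has no tuning parameter and has long been a benchmark in simulations [20, 17], but its risk has resisted analysis. We show that its regret is optimal up to a logarithmic factor, uniformly in $\Sigma$, for $p\ll n$, for $p\asymp n$ with $p/n$ away from 1, and in the regime (1.1).

### 1.1 Some related results on eigenvalue shrinkage

James and Stein [10] found the minimax risk under (1.2), which has order $p^2/n$ for $p\le n$. Stein's algorithm is described by Lin and Perlman [20], and Haff [9] derived a related estimator by minimizing the risk estimate under order constraints. The effect of isotonization was studied in [23, 22]. We know of no earlier proof that the regret of Stein's estimator is even $o(p)$ when $p\asymp n$.

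The closest results come from random matrix theory. Ledoit and Péché [15] identified the limiting oracle. Ledoit and Wolf [16, 17] constructed estimators with regret $o(p)$ when $p/n$ converges and the population spectrum is bounded and convergent. One of these is a smoothed version of Stein's formula. The papers [14, 4, 19] obtain polynomial rates for oracle values and shrinkage estimators when $p\asymp n$. They use local laws [12], and therefore assume regularity of the limiting spectral density. Recent local laws allow dependent coordinates [8, 18]. For finite-rank perturbations of the identity, optimal shrinkage was determined in [7].

Optimal LSS tests [6] and recovery of the population eigenvalues [13] are different problems. Stein's estimator makes no attempt to recover the population eigenvalues.

### 1.2 An overview of the results and contributions

Theorem 3.1 bounds the regret of Stein's estimator by $C(m/N)\log^3N$. For $p\asymp n$, the excess loss is thus $O(\log^3n)$, while the loss itself can have order $p$. In the regime (1.1) the total excess tends to zero for every $\alpha>1$. The bound is non-asymptotic and does not involve the condition number of $\Sigma$. It covers spikes of any number and size, critical spikes, and spectra with cusps or many components. Theorem 3.2 gives the matching lower bound $m/(p+n)$.

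Section 2 defines the estimator. Section 3 states the theorems and explains the method, and Section 4 gives applications. Section 5 collects the tools, Section 6 treats local statistics, and Sections 7 and 8 complete the proofs. Appendix A proves a deterministic bound on the estimator.

**Conventions and notations.** We write $\mathsf L=\log N$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $\tau$. For a vector $v$ and an index set $J$, we put $v(J)=\sum_{j\in J}v_j$ and $\operatorname{Av}_Jv=v(J)/|J|$.

## 2 The model and Stein's estimator

**Assumption 2.1.**

1. The data matrix is $Y=\Sigma^{1/2}X$, where $X$ is $p\times n$ with independent $\mathcal N(0,1)$ entries.
2. The matrix $\Sigma$ is positive definite and otherwise arbitrary.
3. For a fixed $\tau>0$, the numbers $m=\min(p,n)$ and $N=\max(p,n)$ satisfy $N\ge(1+\tau)m$.

Let $\lambda_1>\dots>\lambda_m$ be the nonzero eigenvalues of $S=YY^*$, with unit eigenvectors $\mathbf u_i$. Put
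$$b_i=\mathbf u_i^*\Sigma^{-1}\mathbf u_i,\qquad \ell(t)=t-1-\log t .$$
For $\varphi\in(0,\infty)^m$ let $\Sigma_\varphi=\sum_i\varphi_i\mathbf u_i\mathbf u_i^*+B$. Here $B=0$ if $p<n$, and $B$ is any positive definite operator on $\ker S$ if $p>n$. Up to terms that do not depend on $\varphi$, the loss of $\Sigma_\varphi$ is $\sum_i(b_i\varphi_i-\log\varphi_i)$. Hence the oracle uses $\varphi_i=1/b_i$. For any $B$, the regret of a rule $\varphi=\varphi(Y)$ is
$$\operatorname{Reg}(\varphi,\Sigma):=\mathbb E\Big[L(\Sigma_\varphi,\Sigma)-\min_{\varphi'}L(\Sigma_{\varphi'},\Sigma)\Big]=\mathbb E\sum_{i=1}^m\ell(b_i\varphi_i). \tag{2.1}$$

Stein's uncorrected rule is $\lambda_i/A_i$, where
$$A_i=N-m+1+2\lambda_i\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}. \tag{2.2}$$
For $p>n$ this is his formula with $p$ and $n$ exchanged. Consider the points $(\sum_{i\le a}\lambda_i,\sum_{i\le a}A_i)$, $0\le a\le m$. Let $\beta_i$ be the slope of their greatest convex minorant over the $i$th step. Equivalently, $\beta_1\le\dots\le\beta_m$ and
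$$Z_a:=\sum_{i\le a}(A_i-\lambda_i\beta_i)\ge0,\qquad Z_a=0\ \text{ if } a=m\text{ or }\beta_a<\beta_{a+1}. \tag{2.3}$$
A *block* is a maximal index interval on which $\beta$ is constant.

**Definition 2.2.** Stein's isotonized rule is $\widehat\varphi_i=1/\beta_i$. On a block $J$ it equals $\lambda(J)/A(J)$. We write $\widehat\Sigma=\Sigma_{\widehat\varphi}$.

**Lemma 2.3.** *For any $\lambda_1>\dots>\lambda_m>0$ and every $i$,*
$$q_-\le\lambda_i\beta_i\le q_+,\qquad q_\pm:=(\sqrt{N+1}\pm\sqrt m)^2 .$$

*Proof.* See Appendix A. ∎

**Remark 2.4.** The algorithm in [20] first merges each group with negative $A$-sum into the preceding group. It then merges adjacent groups whose ratios are out of order. Since all slopes $\beta_i$ are positive, neither step removes a vertex of the convex minorant. The algorithm stops at a convex polygon, so its output is the rule in Definition 2.2.

## 3 Main results

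### 3.1 The oracle inequality and its optimality

**Theorem 3.1 (Oracle inequality).** *Under Assumption 2.1,*
$$\operatorname{Reg}(\widehat\varphi,\Sigma)\le C\,\frac mN\,\log^3N,$$
*where $C$ depends only on $\tau$.*

**Theorem 3.2 (Lower bound).** *For all $p,n$ and every rule $\varphi(Y)$,*
$$\sup_\Sigma\operatorname{Reg}(\varphi,\Sigma)\ge\frac m{p+n}.$$
*If $N$ exceeds an absolute constant, the supremum over $\frac49I\le\Sigma\le4I$ is already at least $m/(20N)$.*

**Remark 3.3.** The two bounds differ by a factor of order $\log^3N$, and we do not determine the true power of the logarithm. The proof uses Gaussianity in an essential way, whereas [5] allows general entries. We do not treat $p/n\to1$, or the Frobenius loss for $\Sigma$ itself. For $p>n$ we say nothing about the choice of $B$. The best scalar value of $B$ depends on $\operatorname{Tr}\Sigma^{-1}$, which can be made arbitrarily large with almost no effect on the law of $\lambda$.

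### 3.2 Proof strategy

Put $\bar b_i=\mathbb E[b_i\mid\lambda]$ and $\xi_i=A_i-\lambda_i\bar b_i$. The vector $\xi/2$ is the score of the density of $(\log\lambda_i)$, and convexity shows that $\bar b$ is monotone. These facts and (2.3) bound the regret, essentially, by $N^{-1}\mathbb E\sum_i\xi_i\log\beta_i$. The same quantity controls the conditional variances of the $b_i$, so no separate study of eigenvectors is needed.

After summation by parts, we need only *lower* bounds on partial sums of $\xi$. These sums have heavy upper tails, caused by nearly colliding eigenvalues, but isotonization makes the upper tails irrelevant. We divide the logarithmic spectral axis into cells of widths $\delta_s$ with $\sum_sN\delta_s^2\le Cm\mathsf L$. In each cell, the partial sums are at least $-CN\delta_s\mathsf L$ and $\log\beta$ varies by at most $C\delta_s\mathsf L$. Multiplying and summing gives the theorem.

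Several ingredients have precedents. The integration by parts is that of Stein and Haff [25, 9]. The change of variables in Lemma 5.4 is standard for log-gases [11]. Bounding the error of isotonic regression through total variation is classical; see [27]. The cell width is modelled on a function of Biane [1]. The main new step is to use the monotonicity of $\bar b$ in place of a local law.

## 4 Statistical applications

### 4.1 Adaptive minimaxity

Write $R(\widetilde\Sigma,\Sigma)=\mathbb EL(\widetilde\Sigma,\Sigma)$.

**Corollary 4.1.** *Suppose $n\ge(1+\tau)p$. Let $\Theta$ be any set of positive definite matrices that is invariant under orthogonal conjugation. Then*
$$\sup_{\Sigma\in\Theta}R(\widehat\Sigma,\Sigma)\le\inf_{\widetilde\Sigma}\sup_{\Sigma\in\Theta}R(\widetilde\Sigma,\Sigma)+C\,\frac pn\log^3n,$$
*where the infimum is over all estimators.*

Taking $\Theta$ to be a single orbit shows that knowing the population eigenvalues exactly would save at most $C(p/n)\log^3n$. Taking $\Theta$ to be the whole cone shows that Stein's estimator is minimax up to a factor $1+O(p^{-1}\log^3n)$.

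### 4.2 Eigenvector overlaps and the precision matrix

**Corollary 4.2.** *Under Assumption 2.1, if $N-m\ge8$, then*
$$\frac1m\sum_{i=1}^m\mathbb E\Big(\frac{\beta_i}{\mathbf u_i^*\Sigma^{-1}\mathbf u_i}-1\Big)^2\le\frac{C\log^3N}{N}.$$
*For $p<n$, the expected value of $\|\widehat\Sigma^{-1}-\Sigma^{-1}\|_F^2-\min_\varphi\|\Sigma_\varphi^{-1}-\Sigma^{-1}\|_F^2$ is therefore at most $C\|\Sigma^{-1}\|^2(p/n)\log^3n$.*

### 4.3 Dimension much larger than the sample size

**Corollary 4.3.** *In the regime (1.1), the regret of Stein's rule is $O(n^{1-\alpha}\log^3n)$, uniformly in $\Sigma$. The rescaled sample eigenvalues $\varphi_i=\lambda_i/p$ have regret at least $n(n+1)/(2p)$ at $\Sigma=I$.*

Thus rescaling alone cannot give vanishing regret unless $\alpha>2$, while local averaging gives it for every $\alpha>1$.

## 5 Preliminaries and tools

Give the eigenvectors independent uniform signs, and let $U=(\mathbf u_1,\dots,\mathbf u_m)$. The joint density of $(\lambda,U)$, with respect to Lebesgue measure and the uniform measure on orthonormal $m$-frames, is proportional to
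$$\prod_i\lambda_i^{(N-m-1)/2}\prod_{i<j}(\lambda_i-\lambda_j)\,\exp\Big(-\frac12\sum_i\lambda_ib_i\Big). \tag{5.1}$$
See [21, Section 3.2] for $p\le n$ and [26] for $p>n$.

If $p>n$, condition on the range of $S$ and fix an orthonormal basis $V$ of it. By (5.1), $(\lambda,b)$ then has the law it would have for $p$ observations in $\mathbb R^n$ with covariance $(V^*\Sigma^{-1}V)^{-1}$. Our upper bounds are uniform in $\Sigma$. **In proving them we may therefore assume $p=m$ and $n=N$.**

Let $s_-$ and $s_+$ be the extreme singular values of $X$. We have $\lambda_ib_i=|X\mathbf v_i|^2$, where $\mathbf v_i=Y^*\mathbf u_i/\sqrt{\lambda_i}$ is a unit vector in the row space of $X$. Thus
$$s_-^2\le\lambda_ib_i\le s_+^2. \tag{5.2}$$
Each of the events $s_+>\sqrt N+\sqrt m+t$ and $s_-<\sqrt N-\sqrt m-t$ has probability at most $e^{-t^2/2}$ [3, Theorem II.13]. Hence, for a suitable $c_0=c_0(\tau)>0$,
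$$\Omega:=\{c_0\sqrt N\le s_-\le s_+\le3\sqrt N\}\quad\text{satisfies}\quad\mathbb P(\Omega^c)\le2e^{-cN}.$$
Moreover, $s_-^{-2}\le\operatorname{Tr}(XX^*)^{-1}$, which is a sum of $m$ inverse $\chi^2_{N-m+1}$ variables. So $\mathbb Es_-^{-1}\le Cm$, and (5.2) and Lemma 2.3 give
$$\mathbb E\,\ell(b_i/\beta_i)^2\le CN^C. \tag{5.3}$$
This proves Theorem 3.1 for bounded $N$. From now on $N$ is large.

Put
$$x_i=\log\lambda_i,\qquad \bar b_i=\mathbb E[b_i\mid\lambda],\qquad y_i=\lambda_i\bar b_i,\qquad \kappa(u)=\coth(u/2).$$
By (5.1), the density of $x$ on the chamber $x_1>\dots>x_m$ is
$$\mathsf p(x)\propto e^{\frac N2\sum_ix_i+\Psi(\lambda)}\prod_{i<j}\sinh\frac{x_i-x_j}2,\qquad \Psi(\lambda)=\log\int e^{-\frac12\sum_i\lambda_ib_i(U)}\,\mathrm dU .$$
The function $\Psi$ is convex and symmetric in $\lambda$, and $\partial_i\Psi=-\bar b_i/2$. The gradient of a symmetric convex function is ordered like its argument. Therefore
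$$\bar b_1\le\dots\le\bar b_m,\qquad \partial_{\lambda_i}\bar b_i=-\tfrac12\operatorname{Var}(b_i\mid\lambda). \tag{5.4}$$
Also,
$$A_i=N+\sum_{j\ne i}\kappa(x_i-x_j),\qquad \xi_i:=A_i-y_i=2\,\partial_{x_i}\log\mathsf p .$$
The density $\mathsf p$ vanishes on the walls of the chamber and decays exponentially at infinity. Integration by parts gives
$$\mathbb E[\xi_if]=-2\,\mathbb E[\partial_{x_i}f] \tag{5.5}$$
for every Lipschitz $f$. It also applies to $f=\log\bar b_i$, since for fixed $\Sigma$ this function is bounded and its gradient is $O(\lambda_1)$.

**Lemma 5.1 (Basic inequality).**
$$\mathbb E\sum_i\Big[(y_i-\lambda_i\beta_i)\log\frac{y_i}{\lambda_i\beta_i}+\frac{\operatorname{Var}(\lambda_ib_i\mid\lambda)}{y_i}\Big]\le\mathbb E\sum_i\xi_i\log\beta_i .$$

*Proof.* Summation by parts and (2.3) show that $\sum_i(A_i-\lambda_i\beta_i)v_i$ is nonpositive when $v$ is nondecreasing, and zero when $v$ is constant on blocks. By (5.4),
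$$\sum_i(A_i-\lambda_i\beta_i)(\log\bar b_i-\log\beta_i)\le0 .$$
Substitute $A_i=y_i+\xi_i$ and take expectations. By (5.4) and (5.5), $\mathbb E[\xi_i\log\bar b_i]=\mathbb E[\operatorname{Var}(\lambda_ib_i\mid\lambda)/y_i]$. ∎

**Lemma 5.2.** *There are deterministic numbers $\gamma_i$ and a constant $C_0\ge2$ such that the event*
$$\Xi_0=\big\{y_i\le10N\ \text{ and }\ |x_i-\gamma_i|\le\delta_*\ \text{ for all }i\big\},\qquad \delta_*:=C_0\sqrt{\mathsf L/N},$$
*has probability at least $1-CN^{-10}$. Moreover, $\mathbb P(\max_iy_i>10N)\le Ce^{-cN}$.*

*Proof.* By (5.2), $y_i\le9N+\mathbb E[s_+^2\mathbf 1_{\Omega^c}\mid\lambda]$. Markov's inequality gives the last claim.

For $X,X'\in\Omega$ and any vector $\mathbf w$,
$$|X^*\mathbf w|\le\Big(1+\frac{\|X-X'\|}{c_0\sqrt N}\Big)|X'^*\mathbf w| .$$
By the min-max principle, $x_i$ is $2/(c_0\sqrt N)$-Lipschitz on $\Omega$ for the Frobenius norm. Extend it to all matrices with the same Lipschitz constant, and let $\gamma_i$ be the mean of the extension. An $M$-Lipschitz function of $X$ deviates from its mean by more than $t$ with probability at most $2e^{-t^2/2M^2}$ [2, Theorem 5.6]. A union bound finishes the proof. ∎

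**Lemma 5.3.** *On $\Xi_0$ there are numbers $d_1\ge\dots\ge d_m$ such that*
$$\xi_i=d_i-10Nx_i+2\sum_{j\ne i}\frac1{x_i-x_j}. \tag{5.6}$$

*Proof.* Let $\epsilon(u)=\kappa(u)-2/u$ and $\epsilon(0)=0$. This function is increasing. Identity (5.6) holds with
$$d_i=10Nx_i-y_i+N+\sum_j\epsilon(x_i-x_j).$$
For $i<j$, (5.4) gives $y_j\ge y_ie^{-(x_i-x_j)}$. Hence $y_i-y_j\le10N(x_i-x_j)$, and so $d_i\ge d_j$. ∎

**Lemma 5.4 (Change of variables).** *Let $\phi:\mathbb R\to[-1,1]$ be deterministic and $\frac12$-Lipschitz, and put*
$$\mathcal Q(\phi)=N\sum_i\phi(x_i)^2+\sum_{i<j}\Big(\frac{\phi(x_i)-\phi(x_j)}{x_i-x_j}\Big)^2+\sum_i|\phi'(x_i)| .$$
*On $\Xi_0$, outside an event of probability $2e^{-t}$,*
$$\Big|\sum_i\xi_i\phi(x_i)\Big|\le2t+10\,\mathcal Q(\phi).$$

*Proof.* Put $v_i=\phi(x_i)$. The map $x\mapsto x+v$ is a bi-Lipschitz bijection of the chamber. Hence $\mathbb Ee^\Delta=1$, where
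$$\Delta=\log\mathsf p(x+v)-\log\mathsf p(x)+\sum_i\log(1+\phi'(x_i)).$$
By convexity, twice the increment of $\Psi$ is at least $-\sum_iy_i(e^{v_i}-1)\ge-\sum_iy_i(v_i+v_i^2)$. For the Vandermonde factor we use Taylor's formula, $\kappa'(u)\ge-2/u^2$ and $|v_i-v_j|\le|x_i-x_j|/2$. Finally, $\log(1+\phi')\ge-2|\phi'|$. Together these give $2\Delta\ge\sum_i\xi_iv_i-10\mathcal Q(\phi)$ on $\Xi_0$. Apply Markov's inequality, and repeat with $-\phi$. ∎

## 6 Local linear statistics on the optimal scale

### 6.1 A partition adapted to the spectrum

Let $\varepsilon_0=\varepsilon_0(\tau)\in(0,1)$ be the small constant fixed in Lemma 7.1. Define
$$\mathcal S=\Big\{(E',r)\in\mathbb R\times(0,\infty):\sum_j\frac1{(\gamma_j-E')^2+r^2}\ge\varepsilon_0N\Big\},$$
$$\delta(E)=\max\Big\{\delta_*,\ \sup_{(E',r)\in\mathcal S}\Big(r-\frac{|E-E'|}{10}\Big)\Big\}.$$
The function $\delta$ is deterministic, $\frac1{10}$-Lipschitz and at most $\varepsilon_0^{-1/2}$. Since $(E,r)\notin\mathcal S$ for $r>\delta(E)$,
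$$\sum_j\frac1{(\gamma_j-E)^2+\delta(E)^2}\le\varepsilon_0N. \tag{6.1}$$

Choose points $E_s$, $s\in\mathbb Z$, with $E_{s+1}=E_s+\delta(E_s)$. Put
$$\delta_s=\delta(E_s),\qquad \rho_s=N\delta_s,\qquad \eta_s=\sqrt{\mathsf L}/\rho_s .$$
Then $\eta_s\le\delta_s/4$ and $\delta_s/\eta_s\le CN$. Let $\chi_s$ be the piecewise linear function that equals 1 at $E_s$ and 0 at all other $E_{s'}$. These functions sum to 1. The support of $\chi_s$ lies in $[E_s-\frac{10}9\delta_s,E_s+\delta_s]$, and $|\chi_s'|\le C/\delta_s$.

On $\Xi_0$, (6.1) implies
$$\sum_j\frac1{(x_j-u)^2+\delta_s^2}\le33\,\varepsilon_0N\qquad\text{for }|u-E_s|\le3\delta_s. \tag{6.2}$$
In particular, at most $CN\delta_s^2$ of the $x_j$ lie within $4\delta_s$ of $E_s$.

Call $s$ *active* if some $\gamma_j$ lies within $3\delta_s$ of $E_s$. On $\Xi_0$, $\chi_s(x_i)>0$ only for active $s$.

**Lemma 6.1.** *There are at most $Cm$ active cells, and $\sum_{s\text{ active}}N\delta_s^2\le Cm\mathsf L$.*

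*Proof.* Since $\delta$ is $\frac1{10}$-Lipschitz, each $\gamma_j$ activates at most $C$ cells. Active cells with $\delta_s\le4\delta_*$ therefore contribute at most $CmN\delta_*^2\le Cm\mathsf L$.

Suppose $\delta(E)>r\ge\delta_*$. Then some $(E',r')\in\mathcal S$ has $r'>r$ and $|E-E'|<10r'$. It follows that $\sum_j((\gamma_j-E)^2+r^2)^{-1}\ge\varepsilon_0N/201$. The integral of this sum over $E$ is $\pi m/r$. Hence the set $\{\delta>r\}$ has length at most $Cm/(rN)$.

The intervals $[E_s,E_{s+1}]$ with $2r<\delta_s\le4r$ lie in this set, so they contribute at most $Cm$. Sum over the $O(\mathsf L)$ relevant values $r=2^k\delta_*$. ∎

### 6.2 A one-sided bound for sharply truncated statistics

Let $G(z)=\sum_i(x_i-z)^{-1}$.

**Theorem 6.2.** *There is an event $\Xi\subset\Xi_0$ of probability at least $1-CN^{-10}$ on which the following hold for every active $s$.*

1. $\operatorname{Im}G(u+\mathrm i\eta_s)\le C\rho_s$ *whenever* $|u-E_s|\le3\delta_s$.
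2. $\big|\sum_i\xi_i\chi_s(x_i)\big|\le C\rho_s\mathsf L$.
3. $\sum_{i\le a}\xi_i\chi_s(x_i)\ge-C\rho_s\mathsf L$ *for every* $a$.

*Proof.* We omit the subscript $s$. Let $\theta_u$ be 0 on $(-\infty,u]$, 1 on $[u+\eta,\infty)$, and linear in between. Let $\varepsilon>0$ be a small constant, fixed in Step 1. For every active cell and every grid point $u\in E+\eta\mathbb Z$, apply Lemma 5.4 with $t=13\mathsf L$ to the following functions:

- the real and imaginary parts of $x\mapsto\varepsilon h^2/(x-u-\mathrm ih)$, for $h\in\{\eta,\delta\}$ and $|u-E|\le3\delta$;
- the function $\chi\theta_u/\rho$, for $|u-E|\le2\delta$.

The second function has Lipschitz constant at most $C/\sqrt{\mathsf L}$, so all of these are admissible. There are at most $CN^2$ functions in total. Let $\Xi$ be the part of $\Xi_0$ on which all the resulting bounds hold.

**Step 1: the local density.** It suffices to prove part 1 at grid points, because moving $u$ by $\eta$ changes $\operatorname{Im}G(u+\mathrm i\eta)$ by a bounded factor.

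For $z=u+\mathrm ih$, write $I_h=\operatorname{Im}G(z)$ and
$$\mathcal E(z)=G(z)^2-\sum_i\frac{d_i-10Nx_i}{x_i-z}.$$
By (5.6),
$$\mathcal E(z)=\sum_i\frac1{(x_i-z)^2}-\sum_i\frac{\xi_i}{x_i-z}.$$
For the first kind of test function, $\mathcal Q\le\varepsilon^2Nh^3I_h+\varepsilon^2h^2I_h^2+\varepsilon hI_h$. Since $Nh\le\rho$ and $\sqrt{\mathsf L}/h\le\rho$,
$$|\mathcal E(z)|\le C\Big(\frac{\mathsf L}{\varepsilon h^2}+\varepsilon NhI_h+\varepsilon I_h^2+\frac{I_h}h\Big)\le C\varepsilon I_h^2+C_\varepsilon\rho^2. \tag{6.3}$$

Now take $z=u+\mathrm i\eta$ and $z'=u+\mathrm i\delta$. Write $G(z)=R+\mathrm iI$ and $G(z')=R'+\mathrm iI'$. By (6.2), $I'\le C\rho$. We may assume $I\ge I'$. Put
$$t_i=x_i-u,\qquad w_i=|x_i-z|^{-2}-|x_i-z'|^{-2}>0 .$$
Then
$$W:=\sum_iw_i=\frac I\eta-\frac{I'}\delta\ge\frac I{2\eta},\qquad \sum_iw_it_i=R-R',\qquad \sum_iw_it_i^2=\delta I'-\eta I .$$
Let $t_0=(R-R')/W$, so that $\sum_iw_i(t_i-t_0)=0$. The $d_i$ are ordered like the $t_i$, so $\sum_iw_i(t_i-t_0)d_i\ge0$. Consequently
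$$\sum_iw_i(t_i-t_0)(d_i-10Nx_i)\ge-10N\delta I'. \tag{6.4}$$

We compute the left side from the real and imaginary parts of $G^2-\mathcal E$ at $z$ and $z'$. The contribution of $G^2$ is
$$R^2-I^2-R'^2+I'^2-2t_0\Big(\frac{RI}\eta-\frac{R'I'}\delta\Big)=I'^2-I^2-(R-R')^2\Big(1+\frac{2I'}{\delta W}\Big).$$
The contribution of $\mathcal E$ is at most $(|\mathcal E(z)|+|\mathcal E(z')|)(1+|t_0|/\eta)$ in absolute value. Thus (6.4) yields
$$I^2+(R-R')^2\le C\rho^2+\big(|\mathcal E(z)|+|\mathcal E(z')|\big)\Big(1+\frac{2|R-R'|}I\Big).$$
Fix $\varepsilon$ small. By (6.3), either $I\le C\rho$ or $|\mathcal E(z)|+|\mathcal E(z')|\le I^2/4$. In the second case the last term is at most $I^2/2+(R-R')^2/4$, and again $I\le C\rho$. This proves part 1.

In particular, each interval of length $\eta$ within $3\delta$ of $E$ contains at most $C\rho\eta$ of the $x_j$.

**Step 2: smooth truncations.** We claim that $\mathcal Q(\chi\theta_u/\rho)\le C\mathsf L$. The first and third sums in $\mathcal Q$ are bounded by $C$, by (6.2) and Step 1. For the second sum, write $\chi_i=\chi(x_i)$ and $\theta_i=\theta_u(x_i)$, and use
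$$|\chi_i\theta_i-\chi_j\theta_j|\le|\chi_i-\chi_j|+\min(\chi_i,\chi_j)\,|\theta_i-\theta_j| .$$
The squared difference quotient of $\chi$ is at most $C/(\delta^2+(x_i-x_j)^2)$. It vanishes unless one of the two points lies in the support of $\chi$. By (6.2), these terms sum to at most $C\rho^2$.

The difference quotient of $\theta_u$ is at most $C/(\eta+|x_i-u|+|x_j-u|)$. By Step 1, the sum of its squares over pairs in the support of $\chi$ is at most
$$C\rho\sum_{i:\,\chi_i>0}\frac1{\eta+|x_i-u|}\le C\rho^2\mathsf L .$$
This proves the claim, and hence
$$\Big|\sum_i\xi_i\chi_i\theta_u(x_i)\Big|\le C\rho\mathsf L. \tag{6.5}$$
For the smallest grid point, $\theta_u=1$ on the support of $\chi$. This proves part 2.

**Step 3: sharp truncations.** Fix $a$. As $u$ runs through the grid, $\sum_i\chi_i\theta_u(x_i)$ decreases from $\sum_i\chi_i$ to 0. Some convex combination $\theta$ of two consecutive functions $\theta_u$ and $\theta_{u+\eta}$ therefore makes the vector
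$$v_i=\chi_i\big(\mathbf 1_{i\le a}-\theta(x_i)\big)$$
sum to zero. Bound (6.5) also holds for $\theta$. It remains to bound $\sum_i\xi_iv_i$ from below.

We have $v_i\ge0$ for $i\le a$ and $v_i\le0$ for $i>a$. If $v\ne0$, both signs occur, which forces $x_a<u+2\eta$ and $x_{a+1}>u$. Hence $v_i=0$ unless $x_i\in[u,u+2\eta]$, and $\sum_i|v_i|\le C\rho\eta$. By (5.6),
$$\sum_i\xi_iv_i=\sum_id_iv_i-10N\sum_i(x_i-u)v_i+\sum_{i\ne j}\frac{v_i-v_j}{x_i-x_j}.$$
The first term is nonnegative, by the monotonicity of $d$ and the signs of $v$. The second is $O(N\rho\eta^2)=O(\rho^2\eta)$.

In the third term, the jump of $\mathbf 1_{i\le a}$ has a favourable sign, so every quotient is at least $-C/\eta$. Pairs with both points in $[u-\eta,u+3\eta]$ thus contribute at least $-C\rho^2\eta$. For $x_j$ outside this interval, $\sum_iv_i=0$ gives
$$\Big|\sum_i\frac{v_i}{x_i-x_j}\Big|\le C\rho\eta\,\frac{\eta}{(x_j-u)^2+\eta^2}.$$
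By Step 1, the sum of these bounds over $j$ is at most $C\rho^2\eta$. Altogether, $\sum_i\xi_iv_i\ge-C\rho^2\eta=-C\rho\sqrt{\mathsf L}$. This proves part 3. ∎

## 7 Proof of the main theorems

### 7.1 The oscillation of Stein's estimator in a cell

Let $\kappa_\delta$ equal $\kappa$ outside $(-\delta,\delta)$ and be linear on $[-\delta,\delta]$. For bounded $\delta$ and $\delta'/\delta\in[\frac12,2]$,
$$|\kappa_\delta'(u)|\le\frac C{u^2+\delta^2},\qquad |\kappa_\delta(u)-\kappa_{\delta'}(u)|\le\frac{C\delta}{u^2+\delta^2}. \tag{7.1}$$
Define the deterministic quantities
$$F_s=N+\sum_k\kappa_{\delta_s}(E_s-\gamma_k),\qquad g_s=\log[F_s]-E_s,\qquad g=\sum_sg_s\chi_s,$$
where $[F]$ is the point of $[q_-,q_+]$ nearest to $F$. Note that $q_\pm\asymp N$. By (6.1) and (7.1), $|F_{s+1}-F_s|\le C\rho_s$. Hence $g$ is $C$-Lipschitz. Also $g(x)+x\in[\log q_-,\log q_+]$, so Lemma 2.3 gives
$$|\log\beta_i-g(x_i)|\le C\quad\text{for every configuration.} \tag{7.2}$$

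**Lemma 7.1.** *If $\varepsilon_0$ is small enough in terms of $\tau$, then on $\Xi_0$,*
$$|\log\beta_i-g_s|\le C\delta_s\mathsf L\qquad\text{whenever }\chi_s(x_i)>0 .$$

*Proof.* Omit the subscript $s$, and write $\beta=\beta_i$. If $\delta>1$, the claim follows from Lemma 2.3. Assume $\delta\le1$. The constants $c_1$ and $C_1$ below depend on $\tau$ but not on $\varepsilon_0$.

There are points $t_+\in[E+2\delta,E+3\delta]$ and $t_-\in[E-3\delta,E-2\delta]$ with
$$\sum_{k:\,|x_k-t_\pm|\le\delta}\frac1{|x_k-t_\pm|}\le C\rho\mathsf L. \tag{7.3}$$
To find them, remove from each interval the $\delta/(4N)$-neighbourhoods of the $x_k$, and average over the rest. Only $CN\delta^2$ points contribute to the sum. By (6.1), (7.1) and (7.3),
$$F(t_\pm):=N+\sum_k\kappa(t_\pm-x_k)=F+O(\rho\mathsf L).$$

Let $[a,a']$ be the block containing $i$. Put $J=\{j\le a':x_j<t_+\}$ and $u_j=t_+-x_j$. By Lemma 2.3, a block has width at most $\log(q_+/q_-)$ in the variable $x$. Hence $0<u_j\le C_1$ on $J$.

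By (2.3) and the monotonicity of the slopes, $A(J)\le\beta\lambda(J)$. Interactions within $J$ cancel in $A(J)$. Since $\kappa$ decreases on each half-line, $\kappa(x_j-x_k)\ge\kappa(t_+-x_k)$ for $j\in J$ and $k\notin J$. Dividing by $|J|$, and using $\beta e^{t_+}\ge q_-$, we obtain
$$F(t_+)-\sum_{j\in J}\kappa(u_j)\le\beta e^{t_+}\operatorname{Av}_Je^{-u}\le\beta e^{t_+}-c_1N\operatorname{Av}_Ju. \tag{7.4}$$
Chebyshev's sum inequality and (6.2) give
$$\sum_J\frac1{u_j+\delta}\le\operatorname{Av}_J(u+\delta)\sum_J\frac1{(u_j+\delta)^2}\le33\,\varepsilon_0N(\delta+\operatorname{Av}_Ju).$$
Using (7.3) for the terms with $u_j\le\delta$, we get
$$\sum_J\kappa(u_j)\le C\rho\mathsf L+C_1\varepsilon_0N\operatorname{Av}_Ju. \tag{7.5}$$
Choose $\varepsilon_0\le c_1/C_1$. Then (7.4) and (7.5) give $\beta e^{t_+}\ge F-C\rho\mathsf L$.

For the other direction, take $J=\{j\ge a:x_j>t_-\}$ and $u_j=x_j-t_-$. Now $A(J)\ge\beta\lambda(J)$, and the same comparison gives
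$$F(t_-)+\sum_J\kappa(u_j)\ge\beta e^{t_-}\operatorname{Av}_Je^{u}\ge\beta e^{t_-}+c_1N\operatorname{Av}_Ju .$$
Bound (7.5) holds as before, so $\beta e^{t_-}\le F+C\rho\mathsf L$.

Since $|t_\pm-x_i|\le5\delta$ and $\beta\lambda_i\le q_+$, we conclude that $|\beta\lambda_i-F|\le C\rho\mathsf L$. Replacing $F$ by $[F]$ does not increase this distance. Taking logarithms proves the lemma. ∎

### 7.2 Proof of Theorem 3.1

Put $f_i=\log\beta_i-g(x_i)$. Since $g$ is deterministic and $C$-Lipschitz, (5.5) gives
$$\mathbb E\sum_i\xi_i\log\beta_i\le\mathbb E\sum_i\xi_if_i+Cm. \tag{7.6}$$

**On the event $\Xi$.** We have
$$\sum_i\xi_if_i=\sum_s\sum_i\xi_i\chi_s(x_i)(\log\beta_i-g_s).$$
Fix $s$. Let $[a_0,a_1]$ be the interval of indices with $\chi_s(x_i)>0$, and put $T_a=\sum_{i\le a}\xi_i\chi_s(x_i)$. The inner sum equals
$$-\sum_{a=a_0}^{a_1-1}T_a(\log\beta_{a+1}-\log\beta_a)+T_{a_1}(\log\beta_{a_1}-g_s).$$
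The increments of $\log\beta$ are nonnegative. By Theorem 6.2 and Lemma 7.1, this expression is at most $C\rho_s\mathsf L\cdot\delta_s\mathsf L$. Lemma 6.1 now gives
$$\sum_i\xi_if_i\le C\mathsf L^2\sum_{s\text{ active}}N\delta_s^2\le Cm\mathsf L^3 .$$

**Off the event $\Xi$.** For $i<j$, we have $f_i-f_j\le C\min(1,x_i-x_j)$. This follows from (7.2), the Lipschitz bound on $g$, and $\beta_i\le\beta_j$. Hence, for every configuration,
$$\sum_i\xi_if_i=\sum_i(N-y_i)f_i+\sum_{i<j}\kappa(x_i-x_j)(f_i-f_j)\le CN^2+C\sum_iy_i .$$
By (5.2), $\mathbb Ey_i^2\le CN^2$. The Cauchy–Schwarz inequality bounds the contribution of $\Xi^c$ by $CN^2\mathbb P(\Xi^c)^{1/2}\le C$.

It follows from (7.6) that the right side of Lemma 5.1 is at most $Cm\mathsf L^3$.

**From the basic inequality to the loss.** Let $\mathcal Y=\{\max_iy_i\le10N\}$, which is determined by $\lambda$. We use the inequality $(y-y')^2\le\max(y,y')(y-y')\log(y/y')$. Both terms in Lemma 5.1 are nonnegative, so
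$$\mathbb E\,\mathbf 1_{\mathcal Y}\sum_i(\lambda_ib_i-\lambda_i\beta_i)^2=\mathbb E\,\mathbf 1_{\mathcal Y}\sum_i\big[(y_i-\lambda_i\beta_i)^2+\operatorname{Var}(\lambda_ib_i\mid\lambda)\big]\le CNm\mathsf L^3 .$$
On $\Omega$, both $\lambda_ib_i$ and $\lambda_i\beta_i$ lie in $[cN,CN]$. Hence
$$\ell(b_i/\beta_i)\le CN^{-2}(\lambda_ib_i-\lambda_i\beta_i)^2\quad\text{on }\Omega .$$
The complement of $\Omega\cap\mathcal Y$ has probability at most $Ce^{-cN}$. By (5.3), its contribution to the regret is at most $C/N$. Therefore $\operatorname{Reg}(\widehat\varphi,\Sigma)\le Cm\mathsf L^3/N$. ∎

### 7.3 Proof of Theorem 3.2

Here $p$ and $n$ are arbitrary. We use the classical conjugate prior, under which $\Sigma^{-1}$ is Wishart with $k_0\ge p$ degrees of freedom and scale $I/k_0$. Given $Y$, the matrix $\Sigma^{-1}$ is Wishart with $k=n+k_0$ degrees of freedom and scale $(k_0I+S)^{-1}$. So, given $Y$, $b_i$ has the law of $\chi^2_k/(k_0+\lambda_i)$.

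For every rule $\varphi$,
$$\mathbb E[\ell(b_i\varphi_i)\mid Y]\ge\log\mathbb E[b_i\mid Y]-\mathbb E[\log b_i\mid Y]=\log k-\mathbb E\log\chi^2_k\ge\frac1k. \tag{7.7}$$
The last step is the digamma bound $\psi(t)\le\log t-1/(2t)$. The average regret is thus at least $m/k$. Taking $k_0=p$ proves the first claim.

For the second claim take $k_0=16N$. By the singular value bounds quoted in Section 5, the prior gives the class $\frac49I\le\Sigma\le4I$ probability at least $1-2e^{-N/2}$. On this class, clipping each $\varphi_i$ to $[\frac49,4]$ can only decrease the loss. For a clipped rule, $\mathbb E\,\ell(b_i\varphi_i)^2$ under the prior is bounded by an absolute constant $C$. Indeed, $b_i$ lies between the extreme eigenvalues of $\Sigma^{-1}$, whose second moments and inverse second moments are bounded. The worst-case regret on the class is therefore at least $m/(17N)-Cme^{-N/4}$. ∎

## 8 Proof of the corollaries

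**Proof of Corollary 4.1.** Let $R_*(\Sigma)=\mathbb E\min_\varphi L(\Sigma_\varphi,\Sigma)$. This is constant on each orbit. Give $\Sigma_O=O\Sigma O^*$ the prior induced by Haar measure on $O$. The Bayes estimator under (1.2) is $\mathbb E[\Sigma_O^{-1}\mid Y]^{-1}$.

The posterior density of $U^*O$ is proportional to $\exp(-\frac12\sum_i\lambda_ib_i)$, and is invariant under sign changes of the rows. So the Bayes estimator is diagonal in the basis $U$, and its Bayes risk is at least $R_*(\Sigma)$. Every estimator $\widetilde\Sigma$ therefore satisfies
$$\sup_OR(\widetilde\Sigma,\Sigma_O)\ge R_*(\Sigma).$$
Theorem 3.1 gives $R(\widehat\Sigma,\Sigma)\le R_*(\Sigma)+C(p/n)\log^3n$. Take the supremum over $\Sigma\in\Theta$. ∎

**Proof of Corollary 4.2.** As in Section 5, assume $p<n$. On $\Omega$ we have $(\beta_i/b_i-1)^2\le C\ell(b_i/\beta_i)$, and Theorem 3.1 applies. Everywhere, $(\beta_i/b_i-1)^2\le1+CN^2s_-^{-4}$. Since $N-m+1\ge9$, the inverse $\chi^2$ representation gives $\mathbb Es_-^{-8}\le CN^C$. The contribution of $\Omega^c$ is thus exponentially small.

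For the second claim, the excess Frobenius loss equals $\sum_i(\beta_i-b_i)^2$, and $b_i\le\|\Sigma^{-1}\|$. ∎

**Proof of Corollary 4.3.** The first claim is Theorem 3.1. At $\Sigma=I$, all $b_i$ equal 1. Bartlett's decomposition of the determinant and the last inequality in (7.7) show that the regret of $\lambda_i/p$ is
$$\sum_{i=1}^n\big(\log p-\mathbb E\log\chi^2_{p-i+1}\big)\ge\sum_{i=1}^n\Big(\log\frac p{p-i+1}+\frac1p\Big)\ge\frac{n(n+1)}{2p}.\qquad∎$$

## Appendix A. Proof of Lemma 2.3

Put $\nu=N-m+1$. Let $[a,a']$ be a block with slope $\beta$. It suffices to prove $\beta\lambda_{a'}\ge q_-$ and $\beta\lambda_a\le q_+$.

**Lower bound.** Let $f$ be positive and nonincreasing on $[\lambda_{a'},\infty)$. All sums below are over indices at most $a'$. The weights $f(\lambda_j)/\lambda_j$ are nondecreasing in $j$, and $Z_{a'}=0$. So (2.3) and summation by parts give
$$\beta\sum_jf(\lambda_j)\ge\sum_j\frac{f(\lambda_j)A_j}{\lambda_j}\ge\nu\sum_j\frac{f(\lambda_j)}{\lambda_j}+\sum_{j\ne k}\frac{f(\lambda_j)-f(\lambda_k)}{\lambda_j-\lambda_k}.$$
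In the second inequality we dropped the positive interactions with indices beyond $a'$.

Write $H(t)=\sum_j(\lambda_j-t)^{-1}$. The choice $f=1$ gives $\beta>0$ and $\nu H(0)\le\beta m$. The choice $f(\lambda)=(\lambda-t)^{-1}$, with $0<t<\lambda_{a'}$, gives
$$\beta H(t)\ge\nu\,\frac{H(t)-H(0)}t-H(t)^2 .$$
With $w=tH(t)$, these inequalities imply
$$\beta t\ge\frac{w(\nu-w)}{w+m}.$$
As $t$ varies, $w$ takes every positive value. Choosing $w=\sqrt{m(N+1)}-m$ gives $\beta\lambda_{a'}\ge\beta t\ge q_-$.

**Upper bound.** Now sum over indices at least $a$; there are $r=m-a+1$ of them. For $t>\lambda_a$, the weights $v_j=(t-\lambda_j)^{-1}$ are nonincreasing in $j$. Put $w=t\sum_jv_j$. We use (2.3) and drop the negative interactions with indices before $a$. This gives
$$\beta(w-r)=\beta\sum_jv_j\lambda_j\le\sum_jv_jA_j\le\nu\sum_jv_j+t\sum_{j\ne k}v_jv_k\le\frac{w(\nu+w)}t .$$
As $t$ varies, $w$ takes every value in $(r,\infty)$. Choosing $w=m+\sqrt{m(N+1)}$ and using $r\le m$ gives $\beta\lambda_a\le\beta t\le q_+$. ∎
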